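\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\overline\partial}
\newcommand{\Kc}{\mathscr{K}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Domination and intersection of positive $\ddc$-closed currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a compact K\"ahler manifold, a smooth positive $\ddc$-closed form is bounded pointwise by a constant times its mass, once the K\"ahler metric is suitably changed in its class. We deduce that positive $\ddc$-closed currents of any bidegree are dominated by positive closed currents, are components of closed currents of finite mass, and admit densities of intersection.
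\end{abstract}

\section{Introduction}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $k$, with $\int\omega^k=1$. The mass of a positive $(p,p)$-current $T$ is $\|T\|:=\int T\wedge\omega^{k-p}$. Unless otherwise stated, positivity and inequalities between forms or currents are meant in the strong sense. Our purpose is to reduce estimates on positive $\ddc$-closed currents to estimates on closed ones, and in particular to intersect several $\ddc$-closed currents.

These currents are unavoidable in the dynamics of foliations. A foliation by curves with isolated singularities always directs a positive $\ddc$-closed current \cite{BS}, and often directs no closed one. Dinh and Sibony showed that regularization and pull-back work for $\ddc$-closed currents as they do for closed currents \cite{DS1,DS2}. Intersection is a different matter. A wedge product or a tensor product of two $\ddc$-closed currents is in general not $\ddc$-closed, so cohomology does not control the masses involved.

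When only one factor is not closed, this difficulty does not arise. Products with closed $(1,1)$-currents having continuous potentials are defined in \cite{DS1}, and a theory of densities is due to Nguy\^en, see \cite[Section 9]{U} and the references there. For two non-closed factors, Forn\ae ss and Sibony introduced an energy in bidegree $(1,1)$ \cite{FS}. With it, Dinh, Nguy\^en and Sibony constructed densities on surfaces and proved the unique ergodicity of generic foliations \cite{DNS}. This method rests on the positivity of $B\wedge\overline B$ for $(2,0)$-forms $B$, which is special to bidegree $(1,1)$.

Let $\Kc$ denote the convex set of K\"ahler forms cohomologous to $\omega$. Here is our main result.

\begin{theorem}\label{th_main}
There is a constant $c>0$, depending only on $(X,\omega)$, with the following properties. Let $T$ be a positive $\ddc$-closed $(p,p)$-current on $X$, $1\le p\le k$.
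\begin{enumerate}
\item[(a)] If $T$ is smooth, there is $\alpha\in\Kc$ such that $T\le c\|T\|\,\alpha^p$ at every point.
\item[(b)] In general, there is a positive closed current $S$ in the class of $c\|T\|\,\omega^p$ such that $T\le S$.
\end{enumerate}
\end{theorem}

The theorem is of a global nature: it fails for germs of currents in $\C^2$, see Proposition \ref{prop_local}. Taking the average of the metrics associated with finitely many forms, we obtain a B\'ezout inequality.

\begin{corollary}
If $T_1,\ldots,T_m$ are smooth positive $\ddc$-closed forms on $X$, then
$$\|T_1\wedge\ldots\wedge T_m\|\le c\,\|T_1\|\cdots\|T_m\|,$$
where $c$ depends only on $(X,\omega)$ and $m$.
\end{corollary}

The counterpart for currents is the existence of densities in the sense of \cite{DS3}. The definition of tangent currents is recalled in Section \ref{sec_inter}.

\begin{theorem}\label{th_density}
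Let $T_1,\ldots,T_m$ be positive $\ddc$-closed currents of arbitrary bidegrees on compact K\"ahler manifolds $X_1,\ldots,X_m$. Let $V$ be a closed submanifold of $X_1\times\cdots\times X_m$, with normal bundle $N$. Then every sequence $\lambda_n\to\infty$ in $\C^*$ has a subsequence along which $T_1\otimes\cdots\otimes T_m$ admits a tangent current along $V$. This current is positive, and it is dominated by a positive closed current on $N$ invariant under dilations. Its mass on a compact set $K\subset N$ is at most $c_K\|T_1\|\cdots\|T_m\|$, with $c_K$ independent of the $T_j$.
\end{theorem}

The diagonal of $X^m$ corresponds to intersections, and the graph of a holomorphic map, dominant or not, corresponds to pull-backs. On surfaces, under a hypothesis on Lelong numbers, the tangent currents to $T_1\otimes T_2$ along the diagonal are closed and invariant under dilations \cite{DNS}. We do not claim this in general. In fact both properties fail in dimension $4$, see Proposition \ref{prop_torus}.

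Assertion (a) also allows us to apply Hodge theory in a metric adapted to the current. This gives a substitute for the Forn\ae ss--Sibony energy in every bidegree.

\begin{theorem}\label{th_cycle}
Let $T$ be a positive $\ddc$-closed $(p,p)$-current on $X$, $1\le p\le k-1$. There is a $(p+1,p-1)$-current $B$ of order zero and of mass at most $c\|T\|$ such that $T+B+\overline B$ is closed. When $p=k-1$, there is moreover a positive closed current $R$ in the class of $\omega^{k-2}$ such that
$$|\langle B,\Phi\rangle|^2\le c\|T\|^2\int R\wedge\Phi\wedge\overline\Phi$$
for every smooth $(0,2)$-form $\Phi$. The constant $c$ depends only on $(X,\omega)$.
\end{theorem}

For $p=1$, it is known that $B$ can be taken in $L^2$ \cite{FS}. For $p\ge2$, Hodge theory in a fixed metric only expresses $B$ as a singular integral of $T$, which gives no bound on its mass. As a last application, we extend the Bedford--Taylor products with bounded potentials to $\ddc$-closed currents, see Theorem \ref{th_bt}.

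The idea of using Yau's theorem \cite{Yau} against an obstruction given by the Hahn--Banach theorem is due to Chiose \cite{Chiose}, and was developed by Xiao \cite{Xiao} and Popovici \cite{Pop}. Inequality \eqref{eq_trace} below is the pointwise fact behind the reverse Khovanskii--Teissier inequalities, see \cite{LX}. In bidegree $(1,1)$, closed currents of controlled mass dominating a pluriclosed metric appear in \cite[Proposition 8]{ST}. Closed $(1,1)$-currents whose Lelong numbers dominate those of a $\ddc$-closed one are constructed in \cite{DNN}. The gluing in Lemma \ref{lemma_glue} follows B\l ocki and Ko\l odziej \cite{BK}. Gao Chen used such a gluing to preserve a convex constraint \cite{Chen}.

\section{Adapted K\"ahler metrics}

In this section we prove Theorem \ref{th_main}. Let $T$ be a weakly positive $(p,p)$-form and $\alpha$ a positive definite $(1,1)$-form at a point of $X$. Define
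$$H(T,\alpha):=\max_P\frac{T_{|P}}{(\alpha^p)_{|P}},$$
where $P$ runs over the complex $p$-planes of the tangent space. If $T$ and $\alpha$ are continuous forms on $X$, then $H(T,\alpha)$ is a continuous function.

\begin{lemma}\label{lemma_linear}
The function $\alpha\mapsto H(T,\alpha)$ is convex, non-increasing and homogeneous of degree $-p$. We have
\begin{equation}\label{eq_trace}
H(T,\alpha)\,\alpha^k\le\binom kp\,T\wedge\alpha^{k-p}.
\end{equation}
Moreover, with a constant $c_k$ depending only on $k$,
\begin{equation}\label{eq_norm}
|T|_\alpha\le c_kH(T,\alpha)\qquad\text{and}\qquad \pm T\le c_kH(T,\alpha)\,\alpha^p.
\end{equation}
\end{lemma}

\begin{proof}
On positive definite Hermitian matrices of size $p$, the function $1/\det$ is convex, non-increasing and homogeneous of degree $-p$. This gives the first assertion.

Choose an $\alpha$-orthonormal basis whose first $p$ vectors span a plane $P$ where the maximum is attained. The quotient $\binom kp\,T\wedge\alpha^{k-p}/\alpha^k$ is the sum of the numbers $T_{|Q}/(\alpha^p)_{|Q}$ over the coordinate $p$-planes $Q$. They are all non-negative, and \eqref{eq_trace} follows.

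Finally, $\Phi\mapsto\max_P|\Phi_{|P}/(\alpha^p)_{|P}|$ is a norm on real $(p,p)$-forms, and $\alpha^p$ is an interior point of the cone of strongly positive forms, see \cite[III.1]{Dem}. This gives \eqref{eq_norm}. The constant depends only on $k$ because we can work in an $\alpha$-orthonormal basis.
\end{proof}

We first obtain the desired bound up to an error which is small in $L^1$. Put $c_0:=2^p\binom kp$.

\begin{lemma}\label{lemma_hb}
Let $T$ be a smooth weakly positive $\ddc$-closed $(p,p)$-form of mass $1$. For every $\epsilon>0$, there is $\alpha\in\Kc$ such that
$$\int_X\big(H(T,\alpha)-c_0\big)^+\omega^k\le\epsilon.$$
\end{lemma}

\begin{proof}
Let $\Cc$ be the set of real functions $h\in L^1(X)$ such that $h\ge H(T,\alpha)$ almost everywhere for some $\alpha\in\Kc$. By Lemma \ref{lemma_linear}, this set is convex. It is enough to show that the constant $c_0$ belongs to its closure.

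Assume the contrary. The Hahn--Banach theorem gives $\varphi\in L^\infty(X)$ and $\delta>0$ such that
\begin{equation}\label{eq_sep}
\int h\varphi\,\omega^k\ge c_0\int\varphi\,\omega^k+\delta\qquad\text{for all }h\in\Cc.
\end{equation}
Since $\Cc$ is stable under addition of non-negative functions, we have $\varphi\ge0$. As $\varphi\ne0$, we can assume that $\int\varphi\,\omega^k=1$. Choose smooth functions $\varphi_n>0$ of integral $1$ converging to $\varphi$ in $L^1$. By Yau's theorem, there are $\alpha_n\in\Kc$ with $\alpha_n^k=\varphi_n\omega^k$. The functions
$$h_n:=H\Big(T,\frac{\alpha_n+\omega}2\Big)$$
belong to $\Cc$. They satisfy $h_n\le2^pH(T,\alpha_n)$ and also $0\le h_n\le2^pH(T,\omega)$. In particular they are uniformly bounded. Hence, by \eqref{eq_trace},
$$\int h_n\varphi\,\omega^k=\int h_n\,\alpha_n^k+o(1)\le c_0\int T\wedge\alpha_n^{k-p}+o(1).$$
The form $\alpha_n^{k-p}-\omega^{k-p}$ is $\ddc$-exact and $T$ is $\ddc$-closed. So the last integral is equal to $1$. This contradicts \eqref{eq_sep}.
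\end{proof}

In order to remove the error, we average $\alpha$ at a small scale. Fix finitely many charts $U_i$, each identified with the ball of radius $3$ in $\C^k$ by coordinates defined near its closure. Let $U_i'$ and $U_i''$ be the concentric balls of radii $2$ and $1$, and assume that the $U_i''$ cover $X$. Let $\rho_r$ be a standard smoothing kernel supported in the ball of radius $r$. We write $*_i$ for the convolution, coefficient by coefficient, in the chart $U_i$.

\begin{lemma}\label{lemma_glue}
There are constants $b\ge1$ and $r_0>0$ with the following property. For every $\alpha\in\Kc$ and $0<r<r_0$, there is $\widetilde\alpha\in\Kc$ such that, at each point $x$, the form $b\widetilde\alpha$ dominates a convex combination of the forms $\alpha*_i\rho_r$ with $x\in U_i'$.
\end{lemma}

\begin{proof}
All constants in this proof are independent of $\alpha$ and $r$. Write $\alpha=\omega+\ddc u$ with $\max u=0$. Such functions $u$ form a bounded family in $L^1(X)$. Put $u_i:=u*_i\rho_r$. We claim that for $r$ small,
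\begin{equation}\label{eq_osc}
|u_i-u_j|\le A\quad\text{on }\overline{U_i'}\cap\overline{U_j'}
\end{equation}
for some constant $A$.

On $U_i$, the function $v:=u+C\|z\|^2$ is psh for a suitable constant $C$. Fix $x\in\overline{U_i'}$, and let $m(s)$ be the maximum of $v$ on the closed ball $\mathbb B(x,s)$. The function $m$ is increasing and convex in $\log s$. Moreover, $m(1/2)$ is bounded from above, and $m(1/4)$ is bounded from below because of the $L^1$ bound. Therefore, $m(4s)-m(s)$ is bounded for $s\le1/8$.

Let $y\in\mathbb B(x,s)$ be such that $v(y)=m(s)$. We have $\mathbb B(x,s)\subset\mathbb B(y,2s)\subset\mathbb B(x,4s)$. By the submean inequality at $y$, the mean of the non-negative function $m(4s)-v$ on $\mathbb B(x,s)$ is at most $4^k(m(4s)-m(s))$. So $u$ differs from a constant by a function whose modulus has bounded mean on $\mathbb B(x,s)$. If $x$ also belongs to $\overline{U_j'}$, both $u_i(x)$ and $u_j(x)$ are averages of $u$ with respect to densities of size $O(r^{-2k})$, supported in a ball $\mathbb B(x,s)$ with $s$ a fixed multiple of $r$. This proves \eqref{eq_osc}.

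Choose smooth functions $0\le\chi_i\le1$ with compact support in $U_i'$ and equal to $1$ on $U_i''$. Let $\widetilde u(x)$ be the regularized maximum of the numbers
$$u_i(x)+(A+3)\chi_i(x)\qquad\text{with }x\in U_i'.$$
Recall from \cite[I.5.18]{Dem} that the regularized maximum is smooth, convex, non-decreasing in each variable, and commutes with the addition of a constant. It is unchanged when one deletes a variable which is smaller than another one by at least $2$. By \eqref{eq_osc}, the term of index $i$ can be deleted near $\partial U_i'$. So $\widetilde u$ is smooth on $X$, and at each point
$$\ddc\widetilde u\ge\sum t_i\,\ddc\big(u_i+(A+3)\chi_i\big)$$
with $t_i\ge0$ and $\sum t_i=1$. On $U_i'$ we have $\ddc u_i\ge\alpha*_i\rho_r-2\omega$ if $r_0$ is small. Hence $b\omega+\ddc\widetilde u\ge\sum t_i\,\alpha*_i\rho_r$ for a large constant $b$. It is enough to take $\widetilde\alpha:=\omega+b^{-1}\ddc\widetilde u$.
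\end{proof}

\begin{proposition}\label{prop_key}
There is a constant $c$, depending only on $(X,\omega)$, such that for every smooth weakly positive $\ddc$-closed $(p,p)$-form $T$, some $\alpha\in\Kc$ satisfies $H(T,\alpha)\le c\|T\|$ on $X$.
\end{proposition}

\begin{proof}
We can assume $T\neq0$ and replace $T$ by $(T+\|T\|\omega^p)/(2\|T\|)$. So $T$ has mass $1$ and is strictly positive on every $p$-plane. Identify the tangent spaces over $U_i$ using the coordinates. By uniform continuity, there is $r<r_0$ such that $T(x)_{|P}\le2T(y)_{|P}$ for all $i$ and $P$, all $x\in U_i'$ and all $y$ with $\|x-y\|\le r$.

With $r$ now fixed, apply Lemma \ref{lemma_hb} with $\epsilon$ so small that $H(T,\alpha)*_i\rho_r\le c_0+1$ on each $U_i'$. Jensen's inequality gives, for $x\in U_i'$,
\begin{align*}
H\big(T(x),(\alpha*_i\rho_r)(x)\big)&\le\int H\big(T(x),\alpha(y)\big)\rho_r(x-y)\,dy\\
&\le2\int H\big(T(y),\alpha(y)\big)\rho_r(x-y)\,dy\le2(c_0+1).
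\end{align*}
By Lemma \ref{lemma_linear}, the form $\widetilde\alpha$ of Lemma \ref{lemma_glue} satisfies $H(T,\widetilde\alpha)\le2(c_0+1)b^p$. The scale $r$ depends on $T$, but $b$ does not.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th_main}]
Assertion (a) follows from Proposition \ref{prop_key} and \eqref{eq_norm}.

For (b), we use the regularization theorem of \cite{DS1}. It gives smooth positive $\ddc$-closed $(p,p)$-forms $T_n^\pm$ such that $T_n:=T_n^+-T_n^-$ converges to $T$ and $\|T_n^\pm\|\le c\|T\|$, with $c$ depending only on $(X,\omega)$. Let $\alpha_n^\pm$ be the metrics associated with $T_n^\pm$ by Proposition \ref{prop_key}, and put $\alpha_n:=(2\omega+\alpha_n^++\alpha_n^-)/4\in\Kc$. By Lemma \ref{lemma_linear}, after increasing $c$, we have
\begin{equation}\label{eq_approx}
\alpha_n\ge\omega/2,\qquad|T_n|_{\alpha_n}\le c\|T\|\qquad\text{and}\qquad T_n\le c\|T\|\,\alpha_n^p.
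\end{equation}
The forms $\alpha_n^p$ are positive, closed and of mass $1$. Any limit value $S$ of $c\|T\|\alpha_n^p$ satisfies (b).
\end{proof}

\section{Completion to a closed current}

We prove here Theorem \ref{th_cycle}. The point is that the following estimate does not depend on the metric.

\begin{lemma}\label{lemma_hodge}
Let $\alpha$ be a K\"ahler form and $T$ a smooth real $\ddc$-closed $(p,p)$-form on $X$. There is a smooth $(p+1,p-1)$-form $B$ such that $T+B+\overline B$ is closed and $\|B\|_{L^2(\alpha)}\le\|T\|_{L^2(\alpha)}$.
\end{lemma}

\begin{proof}
We use the adjoints and the scalar product defined by $\alpha$. The Laplacians of $\partial$ and $\dbar$ coincide. Their Green operator $G$ commutes with $\partial$ and $\dbar$, and $\partial$ anticommutes with $\dbar^*$. Define $B:=-\dbar^*G\partial T$. Then $\partial B=0$. The form $\partial T$ is $\dbar$-closed and has no harmonic part, so $\dbar B=-\partial T$. These two identities and their conjugates say that $T+B+\overline B$ is closed. Finally,
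$$(B,B)=(G\partial T,\dbar\,\dbar^*G\partial T)=(G\partial T,\partial T)=(\partial^*\partial GT,T)\le(T,T),$$
since $\partial^*\partial G$ is an orthogonal projection.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th_cycle}]
Take $T_n$ and $\alpha_n$ as in \eqref{eq_approx}, and let $B_n$ be given by Lemma \ref{lemma_hodge}. All the metrics $\alpha_n$ have the same volume, so $\|B_n\|_{L^2(\alpha_n)}\lesssim\|T\|$. For a smooth test form $\Phi$, we get
\begin{equation}\label{eq_cs}
|\langle B_n,\Phi\rangle|^2\lesssim\|T\|^2\int|\Phi|_{\alpha_n}^2\alpha_n^k.
\end{equation}
As $\alpha_n\ge\omega/2$, we have $|\Phi|_{\alpha_n}\le2^k|\Phi|_\omega$. Hence the mass of $B_n$ with respect to $\omega$ is at most a constant times $\|T\|$. Any limit value $B$ of $B_n$ satisfies the first assertion.

When $p=k-1$, the form $\Phi$ has bidegree $(0,2)$. Then $|\Phi|^2_{\alpha_n}\alpha_n^k$ is equal to $\alpha_n^{k-2}\wedge\Phi\wedge\overline\Phi$ up to a positive factor depending only on $k$. Extract a further subsequence such that $\alpha_n^{k-2}$ converges to a current $R$. The second assertion follows from \eqref{eq_cs}.
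\end{proof}

\section{Intersection of currents}\label{sec_inter}

Let $V$ be a closed submanifold of a compact K\"ahler manifold $Z$. We identify $V$ with the zero section of its normal bundle $N$, and denote by $A_\lambda$ the multiplication by $\lambda\in\C^*$ on $N$. An \emph{admissible chart} is a biholomorphic map $\tau$ from an open set $U\subset Z$ onto an open subset of $N_{|V\cap U}$ which is the identity on $V\cap U$ and induces the identity on the normal bundle. Such charts exist near every point of $V$.

\begin{definition}\rm
Let $T$ be a current on $Z$. A current $T_\infty$ on $N$ is the \emph{tangent current} to $T$ along $V$ for a sequence $\lambda_n\to\infty$ if $(A_{\lambda_n})_*\tau_*T$ converges to $T_\infty$ on $N_{|V\cap U}$ for every admissible chart $\tau$.
\end{definition}

We use the following result of Dinh and Sibony \cite[Theorem 1.1, Sections 2 and 4]{DS3}. Let $S$ be a positive closed current on $Z$ and $K$ a compact subset of $N_{|V\cap U}$. For $|\lambda|$ large, the mass of $(A_\lambda)_*\tau_*S$ on $K$ is at most $c_K\|S\|$. Every sequence $\lambda_n\to\infty$ has a subsequence for which $S$ admits a tangent current, and this current is positive, closed and invariant under the maps $A_\lambda$.

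\begin{proof}[Proof of Theorem \ref{th_density}]
Let $S_j\ge T_j$ be given by Theorem \ref{th_main}. If $T_j$ has bidegree $(0,0)$, it is constant and we take $S_j=T_j$. Put $T:=T_1\otimes\cdots\otimes T_m$ and $S:=S_1\otimes\cdots\otimes S_m$. The current $S$ is closed, we have $0\le T\le S$, and $\|S\|\lesssim\|T_1\|\cdots\|T_m\|$. Since $A_\lambda$ and $\tau$ are holomorphic,
\begin{equation}\label{eq_dil}
0\le(A_\lambda)_*\tau_*T\le(A_\lambda)_*\tau_*S.
\end{equation}
So the currents $(A_\lambda)_*\tau_*T$ have locally bounded mass. We can extract a subsequence of $(\lambda_n)$ for which $S$ has a tangent current and $(A_{\lambda_n})_*\tau_*T$ converges in finitely many admissible charts covering $V$.

Let $\tau$ be one of these charts and $\tau'$ any admissible chart. In local coordinates $(x,w)$ on $N$, linear on the fibers, we have
$$\tau'\circ\tau^{-1}(x,w)=\big(x+O(\|w\|),\,w+O(\|w\|^2)\big).$$
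Thus the holomorphic maps $A_\lambda\circ\tau'\circ\tau^{-1}\circ A_\lambda^{-1}$ converge to the identity, locally uniformly with their derivatives. As the masses are locally bounded, the charts $\tau$ and $\tau'$ give the same limit where both are defined. The local limits therefore define a tangent current. Its properties follow from \eqref{eq_dil}.
\end{proof}

When all factors but one are closed $(1,1)$-currents with bounded potentials, there is a canonical product. For continuous potentials, see \cite[Theorem 5.1]{DS1}.

\begin{theorem}\label{th_bt}
Let $T$ be a positive $\ddc$-closed $(p,p)$-current on $X$. Let $u_1,\ldots,u_m$ be locally bounded psh functions on an open subset of $X$, with $m\le k-p$. Then one can define a positive $\ddc$-closed current $\ddc u_1\wedge\ldots\wedge\ddc u_m\wedge T$, which is the usual product when the $u_i$ are smooth and is continuous along decreasing sequences of psh functions with locally bounded limits.
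\end{theorem}

\begin{proof}
Fix a positive closed current $S\ge T$, and work in a small coordinate ball. Let $(v_i^n)$ and $(w_i^n)$ be two sequences of smooth psh functions decreasing to $u_i$. We first show that
\begin{equation}\label{eq_bt}
\big(\ddc v_1^n\wedge\ldots\wedge\ddc v_m^n-\ddc w_1^n\wedge\ldots\wedge\ddc w_m^n\big)\wedge T\to0.
\end{equation}
The left-hand side is a sum of $m$ terms $\ddc h_n\wedge P_n\wedge T$. Here $h_n=v_i^n-w_i^n$, and $P_n$ is a product of $m-1$ forms $\ddc v_j^n$ or $\ddc w_j^n$. It is enough to use test forms $\chi\Theta$, where $\chi$ is a real test function and $\Theta$ is a positive form with constant coefficients. Define
$$T_n:=P_n\wedge\Theta\wedge T\qquad\text{and}\qquad S_n:=P_n\wedge\Theta\wedge S.$$
These currents have bidimension $(1,1)$, and $0\le T_n\le S_n$. The $S_n$ are closed, and their masses are locally bounded by the Chern--Levine--Nirenberg inequality.

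Since $\langle T_n,\ddc(\chi h_n)\rangle=0$, we have
$$\int\chi\,\ddc h_n\wedge T_n=-\int h_n\,\ddc\chi\wedge T_n-2\int d\chi\wedge d^ch_n\wedge T_n.$$
Let $K$ be the support of $\chi$. By the Cauchy--Schwarz inequality and the bound $T_n\le S_n$, the modulus of this expression is at most a constant times
$$\int_K|h_n|\,\omega\wedge S_n+\Big(\int_Kdh_n\wedge d^ch_n\wedge S_n\Big)^{1/2}.$$
Let $K'$ be a compact neighbourhood of $K$. We use the identity $2dh_n\wedge d^ch_n=\ddc h_n^2-2h_n\ddc h_n$, a cut-off function and Stokes' formula for the closed current $S_n$. As the $h_n$ are uniformly bounded on $K'$, both integrals above are at most a constant times
$$\int_{K'}\big[(v_i^n-u_i)+(w_i^n-u_i)\big]\big(\omega+\ddc v_i^n+\ddc w_i^n\big)\wedge S_n.$$

Now recall the Bedford--Taylor convergence theorem \cite{BT}, \cite[III.3.7]{Dem}. For a positive closed current $S$, the current $f_0\,\ddc f_1\wedge\ldots\wedge\ddc f_q\wedge S$ is continuous along decreasing sequences of psh functions $f_j$ with locally bounded limits. Apply it with $f_0$ equal to $v_i^n$, to $w_i^n$, and to the constant sequence $u_i$. It shows that the positive measure in the last integral converges weakly to $0$. This proves \eqref{eq_bt}.

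The currents $\ddc v_1^n\wedge\ldots\wedge\ddc v_m^n\wedge T$ are positive and $\ddc$-closed, with locally bounded masses. Applying \eqref{eq_bt} to two subsequences shows that they converge. By \eqref{eq_bt} again, the limit does not depend on the approximation. So the local limits define the desired current.

Finally, let $u_i^n$ be arbitrary psh functions decreasing to $u_i$. If $r_n$ decreases to $0$, the smooth psh functions $u_i^n*\rho_{r_n}$ also decrease to $u_i$. If $r_n$ decreases fast enough, the difference between the products defined by $u_i^n$ and by $u_i^n*\rho_{r_n}$ tends to $0$. The continuity follows.
\end{proof}

\section{Two examples}

We first check that Theorem \ref{th_main} has no local version.

\begin{proposition}\label{prop_local}
There is a positive $\ddc$-closed $(1,1)$-current near $0$ in $\C^2$ which is not dominated by a positive closed current on any neighbourhood of $0$.
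\end{proposition}

\begin{proof}
The function $g(z):=\exp\big(-(-iz)^{-1/2}\big)$ is holomorphic and does not vanish on $\{\Im z>0\}$. It is smooth up to the real axis, flat at $0$, and $|g|\le1$. Let $\Gamma$ be its graph over the upper half of the unit disc. On $\{|z|<1,\ |w|<2\}$, consider the positive current
$$T:=(\Im z)[\Gamma]+\frac1{2\pi}\int_{-1}^1\log\frac3{|w-g(x)|}\,[z=x]\,dx.$$
Let $\varphi$ be a test function and $\psi(z):=\varphi(z,g(z))$. With respect to the Lebesgue measure, Green's formula gives
$$\int_{\Im z>0}(\Im z)\Delta\psi=\int_{-1}^1\psi(x)\,dx\quad\text{and}\quad\frac1{2\pi}\int\log\frac3{|w-g(x)|}\,\Delta_w\varphi(x,w)=-\psi(x).$$
Hence $\ddc T=0$.

Suppose that $T\le S$ on a small ball centered at $0$, with $S$ closed. The Lelong number of $S$ at a point $(z,g(z))$ of $\Gamma$ is at least $\Im z$. By Siu's theorem \cite{Siu}, the set where the Lelong number of $S$ is at least a given $\epsilon>0$ is a proper analytic subset of the ball. So some non-zero holomorphic function $f$ on the ball vanishes on an open piece of $\Gamma$ close to $0$. By analytic continuation, $f(z,g(z))=0$ for all small $z$ with $\Im z>0$. Dividing $f$ by a power of $w$, we can assume that $f(z,0)\not\equiv0$. But $f(z,0)=O(|g(z)|)$ and $g$ is flat at $0$. This is a contradiction.
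\end{proof}

The second example shows that the description of tangent currents obtained on surfaces in \cite{DNS} does not extend to all bidegrees.

\begin{proposition}\label{prop_torus}
On a complex torus of dimension $4$, there are positive $\ddc$-closed $(2,2)$-currents $T_1$ and $T_2$, given by bounded forms on two transverse smooth hypersurfaces, such that no tangent current to $T_1\otimes T_2$ along the diagonal is $\ddc$-closed or invariant under dilations.
\end{proposition}

\begin{proof}
Let $E:=\C/2\pi(\Z+i\Z)$ and $X:=E^4$, with coordinates $(a,b,z_1,z_2)$ and the standard flat form $\omega$. Let $\chi\ne0$ be a smooth real radial function on $\C$ supported in $\{1<|b|<2\}$. For $j\ge1$, define
$$\sigma_j:=4^{-j}\chi(4^jb)\sin(4^j\Re z_1)\,dz_2\qquad\text{and}\qquad\gamma_j:=\dbar\sigma_j+\partial\overline\sigma_j.$$
The real forms $\gamma_j$ are $\ddc$-closed and uniformly bounded, and their supports are disjoint. So for $\delta>0$ small, $\Omega:=\omega+\delta\sum\gamma_j$ is a bounded positive $\ddc$-closed form whose coefficients do not depend on $a$. Put $T_1:=[a=0]\wedge\Omega$, and let $T_2$ be obtained from $T_1$ by exchanging $a$ and $b$.

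The restriction of $\gamma_j$ to a torus $\{(a,b)\}\times E^2$ is
$$\chi(4^jb)\cos(4^j\Re z_1)\,\eta\qquad\text{with}\qquad\eta:=\tfrac12(d\overline z_1\wedge dz_2+dz_1\wedge d\overline z_2).$$
On this torus, $\eta\wedge\omega=0$ and $\eta^2\ne0$. The direct image of $T_1\otimes T_2$ under $(x,x')\mapsto w:=x'-x$ is the function whose value at $w=(w_a,w_b,w_1,w_2)$ is the integral of $T_1(x)\wedge T_2(x+w)$. This is an integral over $\{(0,-w_b)\}\times E^2$. By orthogonality of the cosines, it is equal to
$$F(w)=c_1+c_2\sum_{j\ge1}\chi(4^jw_a)\chi(4^jw_b)\cos(4^j\Re w_1),$$
with constants $c_1$ and $c_2\neq0$. Let $F_\infty$ be defined by the same formula with $j\in\Z$. This function is bounded and not constant, so it is not pluriharmonic. Moreover, $F_\infty(w)-c_1$ and $F_\infty(2w)-c_1$ are non-zero on disjoint sets.

The normal bundle of the diagonal is $X\times\C^4$, and $(x,x')\mapsto(x,w)$ is an admissible chart $\tau$ defined near the whole diagonal. The direct image of $(A_\lambda)_*\tau_*(T_1\otimes T_2)$ by the proper projection onto $\C^4$ is $F(w/\lambda)$. After extraction, any sequence $\lambda_n\to\infty$ can be written $\lambda_n=t_n4^{m_n}$, with $m_n\to\infty$ and $t_n\to t\in\C^*$. So every tangent current has a direct image of the form $F_\infty(w/t)$. Since direct images commute with $\ddc$ and with dilations, the proposition follows.
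\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{BT} Bedford, E. and Taylor, B.A. A new capacity for plurisubharmonic functions, {\it Acta Math.}, {\bf 149} (1982).

\bibitem{BS} Berndtsson, B. and Sibony, N. The $\dbar$-equation on a positive current, {\it Invent. Math.}, {\bf 147} (2002).

\bibitem{BK} B\l ocki, Z. and Ko\l odziej, S. On regularization of plurisubharmonic functions on manifolds, {\it Proc. Amer. Math. Soc.}, {\bf 135} (2007).

\bibitem{Chen} Chen, G. The J-equation and the supercritical deformed Hermitian--Yang--Mills equation, {\it Invent. Math.}, {\bf 225} (2021).

\bibitem{Chiose} Chiose, I. The K\"ahler rank of compact complex manifolds, {\it J. Geom. Anal.}, {\bf 26} (2016).

\bibitem{Dem} Demailly, J.-P. {\it Complex analytic and differential geometry}, online book.

\bibitem{DNN} Dinh, T.-C., Nguyen, D.-B. and Nguy\^en, V.-A. Siu's analyticity theorem for positive pluriharmonic currents, arXiv:2606.29680.

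\bibitem{DNS} Dinh, T.-C., Nguy\^en, V.-A. and Sibony, N. Unique ergodicity for foliations on compact K\"ahler surfaces, {\it Duke Math. J.}, {\bf 171} (2022), arXiv:1811.07450.

\bibitem{DS1} Dinh, T.-C. and Sibony, N. Regularization of currents and entropy, {\it Ann. Sci. \'Ecole Norm. Sup.}, {\bf 37} (2004), 959--971.

\bibitem{DS2} Dinh, T.-C. and Sibony, N. Pull-back of currents by holomorphic maps, {\it Manuscripta Math.}, {\bf 123} (2007).

\bibitem{DS3} Dinh, T.-C. and Sibony, N. Density of positive closed currents, a theory of non-generic intersections, {\it J. Algebraic Geom.}, {\bf 27} (2018), arXiv:1203.5810.

\bibitem{FS} Forn\ae ss, J.E. and Sibony, N. Harmonic currents of finite energy and laminations, {\it Geom. Funct. Anal.}, {\bf 15} (2005).

\bibitem{LX} Lehmann, B. and Xiao, J. Correspondences between convex geometry and complex geometry, arXiv:1607.06161.

\bibitem{Pop} Popovici, D. Sufficient bigness criterion for differences of two nef classes, {\it Math. Ann.}, {\bf 364} (2016). See also arXiv:1505.03457.

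\bibitem{Siu} Siu, Y.-T. Analyticity of sets associated to Lelong numbers and the extension of closed positive currents, {\it Invent. Math.}, {\bf 27} (1974).

\bibitem{Xiao} Xiao, J. Weak transcendental holomorphic Morse inequalities on compact K\"ahler manifolds, {\it Ann. Inst. Fourier}, {\bf 65} (2015).

\bibitem{Yau} Yau, S.-T. On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I, {\it Comm. Pure Appl. Math.}, {\bf 31} (1978).

\bibitem{ST} {\it The verification of the Streets--Tian conjecture}, preprint, arXiv:2612.28035.

\bibitem{U} {\it Uniqueness of tangent currents for positive plurisubharmonic currents}, preprint, arXiv:2612.12647.

\end{thebibliography}
\end{document}
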